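\documentclass[10pt]{amsart}

\title{Unipotent Representations of Complex Groups are Automorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bM}{\mathbf{M}}
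\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}

\begin{document}

\begin{abstract}
We prove that every special unipotent representation of a complex semisimple group, and more generally every member of every Arthur packet, lies in the automorphic dual. The representations attached to distinguished nilpotent orbits for the dual group occur discretely in $L^2(\Gamma\backslash G)$ for a congruence subgroup $\Gamma$. The new cases are non-spherical representations of exceptional groups. We also prove a partial result for the real forms of these groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a real or complex reductive group. Arthur's conjectures on the discrete spectrum (\cite{Art84}, \cite{Art89}) single out finitely many irreducible representations of $G$, the \emph{special unipotent representations}. They were defined by Barbasch and Vogan \cite{BV} for complex groups, and by Adams, Barbasch and Vogan \cite{ABV} in general. Mason-Brown \cite{MB}, who classified those attached to the principal nilpotent orbit, records three expectations about them:

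\begin{enumerate}
\item They should be unitary.
\item They should occur in spaces of automorphic forms.
\item They should be the building blocks for unitary representations with integral infinitesimal character.
\end{enumerate}

The first is now a theorem. See \cite{Bar} and \cite{DM} for complex groups, and \cite{AIMV} and its references for all Arthur packets of real groups. This paper is about the second. It is the property for which these representations were introduced, and in its $L^2$ form it implies the first.

For complex classical groups, (2) follows from Arthur's endoscopic classification \cite{Art13}, as we recall in Section \ref{subsec:main}. For exceptional groups the general results come from residues of Eisenstein series. They give the \emph{spherical} special unipotent representations (Miller \cite{Mil}; see also \cite{DHO}, \cite{KO}, \cite{Heg}) and, for split real groups, the Langlands element of each unipotent packet (Hundley and Miller \cite{HM}). Theta correspondences give further examples, notably the cubic unipotent packets of $G_2$ \cite{GGJ}. We know of no earlier method that reaches the whole packet in types $F_4$, $E_6$, $E_7$ and $E_8$. In this paper we prove (2) for all complex groups.

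\subsection{Automorphic representations}

Let $F$ be either $\QQ$ or an imaginary quadratic field. It has one archimedean place $\infty$, and $F_\infty$ is $\RR$ or $\CC$. Let $\bG$ be a connected semisimple group over $F$, and put $G=\bG(F_\infty)$. A \emph{congruence subgroup} is the intersection of $\bG(F)$ with a compact open subgroup of the finite adelic points of $\bG$. It is a lattice in $G$.

\begin{definition}
An irreducible admissible representation of $G$ is \emph{discretely automorphic} if it is infinitesimally equivalent to a closed subrepresentation of $L^2(\Gamma\backslash G)$ for some congruence subgroup $\Gamma$. The \emph{automorphic dual} of $G$ \textup{(\cite{BLS})} is the closure, in the unitary dual, of the union of the supports of the spaces $L^2(\Gamma\backslash G)$.
\end{definition}

Let $\cO^\vee\subset\fg^\vee$ be a nilpotent orbit for the dual group $\bG^\vee$. Let $\lambda$ be one half of the neutral element of an $\mathfrak{sl}(2)$-triple for $\cO^\vee$. An irreducible representation of $G$ is \emph{special unipotent, attached to} $\cO^\vee$, if its annihilator is the maximal ideal with infinitesimal character $\lambda$ (or $(\lambda,\lambda)$, if $F_\infty=\CC$). The orbit $\cO^\vee$ is \emph{distinguished} if it meets no proper Levi subalgebra.

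The representations studied in \cite{MB} are those with $\cO^\vee=\{0\}$. They are tempered, and every tempered representation is in the automorphic dual. The difficulty lies at the other extreme, with the distinguished orbits.

\subsection{Main results}

\begin{theorem}\label{thm:complex}
Let $F$ be any imaginary quadratic field. Let $\bG$ be a split, simply connected, semisimple group over $F$, and let $G=\bG(\CC)$.
\begin{itemize}
\item[(i)] If $\cO^\vee$ is distinguished, every special unipotent representation of $G$ attached to $\cO^\vee$ is discretely automorphic.
\item[(ii)] Every member of every Arthur packet of $G$ lies in the automorphic dual. In particular, every special unipotent representation does.
\end{itemize}
\end{theorem}

For example, all seven special unipotent representations of $E_8(\CC)$ attached to the orbit $E_8(a_7)$ occur in spaces of square-integrable automorphic forms. The proof does not use the unitarity of Arthur packets, which is therefore a consequence.

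For real groups our result is partial. A member $\pi$ of an Arthur packet $\Pi_\psi$ has a multiplicity $m_\psi(\pi)\geq 1$, recalled in Section \ref{subsec:packets}.

\begin{theorem}\label{thm:real}
Let $\bG$ be an inner form of a split adjoint exceptional group over $\QQ$, and let $G=\bG(\RR)$. Let $\cO^\vee$ be a distinguished orbit whose component group in the adjoint form of $\bG^\vee$ is nontrivial, and let $p$ be a prime listed beside it in Table \ref{table}. Let $\psi$ be the Arthur parameter which is trivial on $W_\RR$ and corresponds to $\cO^\vee$ on $SL_2(\CC)$. Then every $\pi\in\Pi_\psi$ with $p\nmid m_\psi(\pi)$ is discretely automorphic.
\end{theorem}

We do not settle (2) for real groups in general.

For an exceptional group and a distinguished orbit, the proof has three steps.

\begin{enumerate}
\item We choose $s\in\bG^\vee$ of prime power order so that $\cO^\vee$ comes from a principal or subregular orbit for the centralizer $\bH^\vee$ of $s$. The corresponding automorphic representation $\sigma_0$ of the endoscopic group $\bH$ is trivial or minimal. We show that no other discrete automorphic representation of $\bH$ has the same Satake parameters in $\bG^\vee$ (Section \ref{sec:small}).
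\item We compare the simple trace formulas of $\bG$ and $\bH$, using test functions that are invisible to every other endoscopic group. By the first step nothing can cancel the term $\sigma_0$. So every constituent of the transfer of $\sigma_{0,\infty}$ to $G$ is automorphic (Theorem \ref{thm:transfer}).
\item The coefficient of $\pi$ in this transfer is congruent, up to sign, to $m_\psi(\pi)$ modulo a prime above $p$. For complex groups we bound $m_\psi(\pi)$ (Proposition \ref{prop:bound}), and we find that one of at most two choices of $s$ detects $\pi$.
\end{enumerate}

Isolating one endoscopic term by a choice of test function goes back to Labesse and Langlands \cite{LL}; see also \cite{Lab}. The rigidity of minimal representations in the first step is a variant of results of Gan and Savin \cite{GS} and of Kobayashi and Savin \cite{KoS}. We prove the form that we need.

\tableofcontents

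\section{Preliminaries}

We write $\bA$ for the adeles of $F$, and $q_v$ for the order of the residue field at a finite place $v$. Parabolic induction and Jacquet modules are normalized. Test functions are smooth, compactly supported, and finite under a maximal compact subgroup.

\subsection{Spherical representations}\label{subsec:spherical}

Let $\bG$ be a split reductive group with Borel subgroup $\bB$, maximal torus $\bT\subset\bB$ and Weyl group $W$. An element $\mu\in X^*(\bT)\otimes\RR$ defines a positive character $|\cdot|_v^\mu$ of $\bT(F_v)$. Write $I_v(\mu)$ for the induced representation of $\bG(F_v)$, and $\pi_v(\mu)$ for its spherical subquotient. A superscript will indicate the group when necessary. For finite $v$, we denote the Satake parameter of $\pi_v(\mu)$ by $q_v^\mu$.

\begin{proposition}[\cite{Kos}, \cite{Kat}]\label{prop:socle}
If $\mu$ is antidominant, then $\pi_v(\mu)$ is the unique irreducible subrepresentation of $I_v(\mu)$.
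\end{proposition}

For the rest of this subsection, $\bG$ is split semisimple and $\lambda$ is attached to a distinguished orbit. The next theorem is due to M\oe glin \cite{Moe} for classical groups and was completed by Miller \cite{Mil} for exceptional groups. Treatments of all split groups are given in \cite{DHO} and \cite{KO}.

\begin{theorem}\label{thm:spherical}
The representation $\bigotimes_v\pi_v(\lambda)$ occurs discretely in $L^2(\bG(F)\backslash\bG(\bA))$.
\end{theorem}

Let $v$ be finite. We call $\mu$ an \emph{exponent} of a representation of $\bG(F_v)$ if $|\cdot|_v^\mu$ occurs in its Jacquet module along $\bB$. Thus the trivial representation has exponent $-\rho$.

\begin{lemma}\label{lem:elliptic}
Let $v$ be finite, and let $\Theta$ be the character of $\pi_v(\lambda)$.
\begin{itemize}
\item[(i)] $\pi_v(\lambda)$ is not a constituent of any representation induced from an irreducible unitary representation of a proper Levi subgroup.
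\item[(ii)] Let $X\in\fg(F_v)$ be regular elliptic. For all sufficiently small $t\in F_v^\times$, the sum of $\Theta$ over the conjugacy classes in the stable class of $\exp(t^2X)$ is nonzero.
\end{itemize}
\end{lemma}

\begin{proof}
The Aubert dual $\delta$ of $\pi_v(\lambda)$ is square-integrable, because the orbit is distinguished (\cite{KL}, \cite{BM89}). The exponents of $\pi_v(\lambda)$ are the images of those of $\delta$ under the longest element of $W$ (\cite{Aub}). By Casselman's criterion, they are strictly negative on every fundamental coweight. A constituent as in (i) is a subrepresentation of the induced representation. By Frobenius reciprocity it has an exponent whose real part vanishes on a fundamental coweight. This proves (i).

On the regular elliptic set, $\Theta$ agrees up to sign with the character of $\delta$. There the complex conjugate of the character of $\delta$ is the orbital integral of a pseudo-coefficient $f_\delta$, if elliptic tori are given volume one (\cite{Kaz}). The value $f_\delta(1)$ is the formal degree of $\delta$, so it is nonzero. Now apply the Shalika germ expansion. The germ of the identity is a fixed nonzero constant on the elliptic set (\cite{Rog}). The germ of a unipotent class of dimension $d$, evaluated at $\exp(t^2X)$, is proportional to $|t|^{-d}$. So for small $t$ the sum in (ii) is a polynomial in $|t|^{-1}$ with nonzero constant term.
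\end{proof}

\subsection{Arthur packets}\label{subsec:packets}

Let $\psi$ be an Arthur parameter for $G$, with associated Langlands parameter $\phi_\psi$. In \cite[Ch.~22]{ABV}, each irreducible representation $\pi$ of $G$ is assigned a finite-dimensional representation $\tau_\psi(\pi)$ of a component group attached to $\psi$. When $\bG^\vee$ is simply connected, this is the component group of the centralizer of $\psi$. Put
$$m_\psi(\pi)=\dim\tau_\psi(\pi),\qquad \Pi_\psi=\{\pi\mid m_\psi(\pi)\neq0\}.$$

The definition is geometric. Langlands parameters correspond to orbits on a variety. Write $S_\psi$ for the orbit of $\phi_\psi$, and $S_\pi$ for the orbit of the parameter of $\pi$. Then $\pi$ corresponds to a simple perverse sheaf supported on $\overline{S_\pi}$, and $m_\psi(\pi)$ is the multiplicity of the conormal bundle to $S_\psi$ in its characteristic cycle.

For $s$ in the centralizer of $\psi$, there is a virtual representation
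\begin{equation}\label{eq:eta}
\eta_\psi(s)=\sum_{\pi\in\Pi_\psi}\pm\tr\tau_\psi(\pi)(s)\,\pi ,
\end{equation}
with signs that will not matter to us. We write $\eta_\psi=\eta_\psi(1)$.

\begin{theorem}[\cite{ABV}, Ch.~22, Theorem 26.25, Corollary 27.13]\label{thm:ABV}
The following are true:
\begin{itemize}
\item[(i)] $\eta_\psi$ is stable. Members of the L-packet of $\phi_\psi$ have $m_\psi(\pi)=1$. If $\pi\in\Pi_\psi$, then $S_\psi\subset\overline{S_\pi}$.
\item[(ii)] The special unipotent representations attached to $\cO^\vee$ are the members of the packets $\Pi_\psi$, where $\psi$ is trivial on $\CC^\times$ and corresponds to $\cO^\vee$ on $SL_2(\CC)$.
\item[(iii)] Suppose $\psi$ factors through the L-group of an endoscopic group $H$ attached to $s$. Then the endoscopic transfer of $\eta_\psi^H$ is $\eta^G_\psi(s)$, up to a nonzero scalar depending on the normalization of transfer factors.
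\end{itemize}
\end{theorem}

If $G$ is complex and $\psi$ factors through a Levi subgroup $\bL^\vee$, then (iii) says that $\eta_\psi^G$ is parabolically induced from $\eta_\psi^L$.

\subsection{Multiplicities for complex groups}

Suppose $F_\infty=\CC$ and $\cO^\vee$ is distinguished. Then $\cO^\vee$ is even, so $\lambda$ is integral. There is only one parameter $\psi$ as in Theorem \ref{thm:ABV}(ii). Let $A(\cO^\vee)$ be the component group of $\cO^\vee$ in the adjoint form of $\bG^\vee$. Let $W_\lambda\subset W$ be the stabilizer of $\lambda$, and let $X(\lambda,w\lambda)$ denote the principal series representation with that parameter. For an irreducible character $\chi$ of $W$, put
$$R_\chi=\frac1{|W_\lambda|}\sum_{w\in W}\chi(w)X(\lambda,w\lambda).$$

\begin{theorem}[\cite{BV}, Theorem III]\label{thm:BV}
Let $\bar A$ be Lusztig's quotient of $A(\cO^\vee)$. The special unipotent representations attached to $\cO^\vee$ are indexed by the irreducible representations $\xi$ of $\bar A$; call them $X_\xi$. For each conjugacy class $x$ in $\bar A$ there is an irreducible character $\chi_x$ of $W$ such that
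$$R_{\chi_x}=\sum_\xi\tr\xi(x)\,X_\xi .$$
\end{theorem}

In particular, the $X_\xi$ factor through the adjoint group. If $A(\cO^\vee)$ is trivial, the only one is $\pi_\infty(\lambda)$. The next bound is presumably known to experts; compare \cite[Section 12]{BV}.

\begin{proposition}\label{prop:bound}
For every $\xi$, we have $1\leq m_\psi(X_\xi)\leq\dim\xi$.
\end{proposition}

\begin{proof}
The lower bound is Theorem \ref{thm:ABV}(ii). Let $\cP$ be the partial flag variety of $\bG^\vee$ defined by $\lambda$, with base point $o$. The geometry of \cite{ABV} reduces here to that of $\bG^\vee$ acting on $\cP\times\cP$, and $S_\psi$ is the diagonal $\Delta$. The space of virtual representations is dual to the space $\mathcal F$ of invariant constructible functions on $\cP\times\cP$. Under this duality $X(\lambda,w\lambda)$ is evaluation at $(o,wo)$. Up to sign, $\eta_\psi$ is the functional $m$ which gives the multiplicity of the conormal bundle to $\Delta$ in the characteristic cycle. Normalize the sign so that $m(1_\Delta)=1$.

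The space $\mathcal F$ is an algebra under convolution with respect to Euler characteristic, with unit $1_\Delta$. Restriction to torus fixed points identifies it with $\End_W\CC[W/W_\lambda]$. Characteristic cycles of elements of $\mathcal F$ lie on the Steinberg variety $T^*\cP\times_{\fg^\vee}T^*\cP$. Convolution of functions corresponds to convolution of cycles (\cite{Gin}; see also \cite[Ch.~IX]{KaS}), and the latter commutes with restriction to the preimage of an open subset of $\fg^\vee$.

Since $\cO^\vee$ is even, the moment map $T^*\cP\to\overline{\cO^\vee}$ is an isomorphism over $\cO^\vee$. So the part of the Steinberg variety over $\cO^\vee$ is an open subset of the conormal bundle to $\Delta$. On it, the characteristic cycle of $a\in\mathcal F$ is $m(a)$ times that of $1_\Delta$. It follows that $m$ is an algebra homomorphism.

Therefore $m(a)$ is the scalar by which $a$ acts on some irreducible constituent of $\CC[W/W_\lambda]$ of multiplicity one. If $\chi$ is the character of that constituent, then
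$$m(a)=\frac1{|W|}\sum_{w\in W}\chi(w)\sum_{y\in W/W_\lambda}a(y,wy)=\frac1{|W_\lambda|}\sum_{w\in W}\chi(w)\,a(o,wo).$$
That is, $\eta_\psi=\pm R_\chi$. The nonzero $R_\chi$ are the characters of the simple $\mathcal F$-modules, so they are linearly independent. By Theorems \ref{thm:ABV}(ii) and \ref{thm:BV}, $\eta_\psi$ lies in the span of the $R_{\chi_x}$. Hence $\chi=\chi_x$ for some $x$, and $m_\psi(X_\xi)=|\tr\xi(x)|\leq\dim\xi$.
\end{proof}

\subsection{The simple trace formula}

Let $\bG$ be any connected semisimple group over $F$, and let $f=\bigotimes f_v$ be a test function on $\bG(\bA)$. Put
$$T^\bG(f)=\sum_\gamma\mathrm{vol}\big(\bG_\gamma(F)\backslash\bG_\gamma(\bA)\big)\,O_\gamma(f).$$
The sum is over the strongly regular elliptic conjugacy classes in $\bG(F)$, and $O_\gamma$ is the orbital integral.

\begin{theorem}[\cite{Art88}, Theorem 7.1; \cite{Mul}]\label{thm:simple}
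Suppose that at two finite places $f_v$ is supported on strongly regular elliptic elements. Then
$$T^\bG(f)=\sum_\pi a^\bG(\pi)\tr\pi(f),$$
where $\pi$ runs over irreducible unitary representations of $\bG(\bA)$. The coefficients $a^\bG(\pi)$ do not depend on $f$, and the sum converges absolutely in trace norm. The number $a^\bG(\pi)$ is the multiplicity of $\pi$ in the discrete spectrum, unless $\pi$ is a constituent of a representation induced from an irreducible unitary representation of a proper Levi subgroup.
\end{theorem}

For an endoscopic datum $\bH'$, write $f^{\bH'}$ for a Langlands--Shelstad transfer of $f$. Transfers exist by \cite{She}, \cite{Wal} and \cite{Ngo}. At $\infty$ they can be taken finite under a maximal compact subgroup, by \cite{CD}. At almost all places, the transfer of every spherical function is given by the Satake isomorphism (\cite{Hal}).

\begin{theorem}[\cite{Lan}; \cite{KSh}, Section 6.4]\label{thm:stab}
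There are positive constants $\iota(\bG,\bH')$ such that
$$T^\bG(f)=\sum_{\bH'}\iota(\bG,\bH')\,ST^{\bH'}(f^{\bH'}).$$
The sum is over equivalence classes of elliptic endoscopic data. Up to a positive constant, $ST^{\bH'}$ is the sum of the stable orbital integrals over the elliptic, strongly $\bG$-regular stable classes in $\bH'(F)$.
\end{theorem}

\section{Small Endoscopic Data}\label{sec:small}

In this section $\bG$ is an adjoint simple group over $F$ which is an inner form of a split group. Thus $\bG^\vee$ is simply connected.

\subsection{Definition and first properties}

Table \ref{table} lists all distinguished orbits in exceptional Lie algebras with $A(\cO^\vee)\neq1$, together with the orbit $C_3(a_1)=[4,2]$ in $\mathfrak{sp}_6$. Beside each one we give one or two pairs $(\cO_H^\vee,p)$. Here $\cO_H^\vee$ is a distinguished orbit in a semisimple subalgebra $\fh^\vee\subset\fg^\vee$ of maximal rank, written in Bala--Carter notation, and $p$ is a prime. In every case $\cO^\vee_H\subset\cO^\vee$. These inclusions and the groups $A(\cO^\vee)$ are taken from Sommers' tables \cite{Som}.

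\begin{table}[ht]
\caption{Small endoscopic data}\label{table}
\begin{tabular}{|l|c|l|c||l|c|l|c|}
\hline
$\cO^\vee$&$A(\cO^\vee)$&$\cO_H^\vee$&$p$&$\cO^\vee$&$A(\cO^\vee)$&$\cO_H^\vee$&$p$\\
\hline
$C_3(a_1)$&$S_2$&$C_2+C_1$&2&$E_8(a_3)$&$S_2$&$E_7+A_1$&2\\
$G_2(a_1)$&$S_3$&$A_2$&3&$E_8(a_4)$&$S_2$&$D_8$&2\\
$F_4(a_1)$&$S_2$&$B_4$&2&$E_8(b_4)$&$S_2$&$E_7(a_1)+A_1$&2\\
$F_4(a_2)$&$S_2$&$C_3+A_1$&2&$E_8(a_5)$&$S_2$&$D_8(a_1)$&2\\
$F_4(a_3)$&$S_4$&$A_2+\tilde A_2$&3&$E_8(b_5)$&$S_3$&$E_6+A_2$&3\\
&&$A_3+\tilde A_1$&2&$E_8(a_6)$&$S_3$&$A_8$&3\\
$E_6(a_3)$&$S_2$&$A_5+A_1$&2&$E_8(b_6)$&$S_3$&$E_6(a_1)+A_2$&3\\
$E_7(a_3)$&$S_2$&$D_6+A_1$&2&$E_8(a_7)$&$S_5$&$A_4+A_4$&5\\
$E_7(a_4)$&$S_2$&$D_6(a_1)+A_1$&2&&&$D_5(a_1)+A_3$&2\\
$E_7(a_5)$&$S_3$&$A_5+A_2$&3&&&&\\
\hline
\end{tabular}
\end{table}

\begin{definition}
A \emph{small endoscopic datum} for $\cO^\vee$ is a pair $(\cO^\vee_H,p)$ listed beside $\cO^\vee$ in Table \ref{table}.
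\end{definition}

Fix such a datum. There is a decomposition $\fh^\vee=\fh_1^\vee\times\fh_2^\vee$ with the following properties. The orbit $\cO_H^\vee$ is principal in $\fh_2^\vee$. Either $\fh_1^\vee=0$, or $\fh_1^\vee$ is simple of type $D$ or $E$, the orbit is subregular in it, and $\fh^\vee$ is simply laced.

Choose a maximal torus $\bT^\vee\subset\bG^\vee$ whose Lie algebra lies in $\fh^\vee$. Let $W_H\subset W$ be the Weyl groups. Take $\lambda$ to be attached to $\cO^\vee_H$ and dominant for $\fh^\vee$. Then $\lambda=(\lambda_1,\rho_2)$, where $\rho_i$ is attached to the principal orbit of $\fh_i^\vee$. We fix a $W$-invariant Euclidean norm.

\begin{lemma}\label{lem:data}
There is an element $s\in\bT^\vee$ of $p$-power order whose centralizer $\bH^\vee$ is connected with Lie algebra $\fh^\vee$. Moreover:
\begin{itemize}
\item[(i)] $s$ is not conjugate to $sz$ for any central $z\neq1$.
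\item[(ii)] If $\fh_1^\vee\neq0$, then $|\rho_1|>|\lambda|$.
\end{itemize}
\end{lemma}

\begin{proof}
In each case $\fh^\vee$ is obtained by deleting from the affine Dynkin diagram one node whose label is a power of $p$. The corresponding vertex of the fundamental alcove gives an element with centralizer $\fh^\vee$ in $\fg^\vee$. Its order modulo the center is the label. Let $s$ be its $p$-part. The centralizer is connected because $\bG^\vee$ is simply connected.

The center permutes the vertices of the alcove by diagram automorphisms. It is nontrivial only in types $C_3$, $E_6$ and $E_7$, where it has prime order and moves each of the nodes in question. This proves (i).

For (ii), give the roots squared length $2$. For the orbits $E_7(a_4)$, $E_8(b_4)$, $E_8(a_5)$, $E_8(b_6)$ and $E_8(a_7)$, the pairs $(2|\rho_1|^2,2|\lambda|^2)$ are
$$(110,63),\quad(399,232),\quad(280,184),\quad(156,88),\quad(60,40).\qedhere$$
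\end{proof}

Let $\bH$ be the split semisimple group over $F$ dual to $\bH^\vee$. Together with $s$ and the inclusion $\bH^\vee\times W_F\subset\bG^\vee\times W_F$, it is an elliptic endoscopic datum for $\bG$. Let $\psi$ be the Arthur parameter at $\infty$ which is trivial on the Weil group and corresponds to $\cO_H^\vee$. We regard it as a parameter for both groups. Put
$$\sigma_0=\bigotimes_v\pi_v^H(\lambda).$$
By Theorem \ref{thm:spherical}, $\sigma_0$ occurs in the discrete spectrum of $\bH$.

\subsection{The archimedean packet}

\begin{lemma}\label{lem:packetH}
For the group $H=\bH(F_\infty)$, we have $\eta^H_\psi=\pm\pi^H_\infty(\lambda)$.
\end{lemma}

\begin{proof}
The representation $\pi^H_\infty(\lambda)$ lies in the L-packet of $\phi_\psi$, so it has multiplicity one. We must show that $\Pi_\psi$ has no other member. If $F_\infty=\CC$, this follows from Theorem \ref{thm:BV}, since $A(\cO_H^\vee)=1$.

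Let $F_\infty=\RR$. The members of $\Pi_\psi$ are special unipotent. So $\fh_2$ acts on them by zero, and if $\fh_1\neq0$, their annihilator in $U(\fh_1)$ is the Joseph ideal. The identity component $H^0$ has only one irreducible representation with this annihilator, because a split real form of type $D$ or $E$ has a unique minimal representation (\cite{Tam}). A maximal compact subgroup of $H^0$ fixes only one line in $\pi_\infty^H(\lambda)$. Hence this representation is irreducible under $H^0$.

Any $\pi\in\Pi_\psi$ is therefore the twist of $\pi_\infty^H(\lambda)$ by a character of $H/H^0$. Its Langlands parameter is $a\phi_\psi$, for a homomorphism $a:W_\RR\to Z(\bH^\vee)$ trivial on $\CC^\times$. Twisting by $a$ is an automorphism of the geometric parameter space, so $\dim S_\pi=\dim S_\psi$. By Theorem \ref{thm:ABV}(i), $S_\pi=S_\psi$. Thus $a\phi_\psi$ is conjugate to $\phi_\psi$. The element $j\in W_\RR$ has $\phi_\psi(j)=1$, so $a$ is trivial.
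\end{proof}

\subsection{Unitarity at an unramified place}

Many Satake parameters for $\bH$ become conjugate to $q_v^\lambda$ in $\bG^\vee$. Only one of them belongs to a unitary representation.

\begin{proposition}\label{prop:satake}
Let $v$ be finite and let $\nu\in W\lambda$. If $\pi_v^H(\nu)$ is unitary, then $\nu\in W_H\lambda$.
\end{proposition}

\begin{proof}
Write $\nu=(\nu_1,\nu_2)$ and $W_H=W_1\times W_2$. Unitarity of a spherical representation is unaffected by isogeny, so we may treat the two factors separately.

The spherical function with parameter $\nu_2$ is bounded. Hence $\nu_2$ lies in the convex hull of $W_2\rho_2$ (\cite{Mac}). So $|\nu_2|\leq|\rho_2|$, with equality only if $\nu_2\in W_2\rho_2$. Since $|\nu|=|\lambda|$, we are done if $\fh_1^\vee=0$. Otherwise, by Lemma \ref{lem:data}(ii),
\begin{equation}\label{eq:norms}
|\lambda_1|\leq|\nu_1|<|\rho_1| .
\end{equation}
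It is enough to prove that $\nu_1\in W_1\lambda_1$, for then $|\nu_2|=|\rho_2|$.

By \cite{BM89} and \cite{BM93}, the irreducible spherical module $Y$ with central character $\nu_1$ for the graded affine Hecke algebra of $\fh_1$ is unitary. By (\ref{eq:norms}) it is not the trivial module. Let $V$ be the reflection representation of $W_1$. The Hecke algebra is generated by $W_1$ and a $W_1$-stable copy of $V$. This copy does not kill the spherical vector, so $Y$ contains $V$.

We use the Dirac inequality of Barbasch, Ciubotaru and Trapa \cite[Sections 3--5]{BCT}, in the following form. Let $\widetilde W_1$ be the pin cover of $W_1$, and let $\mathcal S$ be a spin module. To each genuine irreducible representation $\tilde\sigma$ of $\widetilde W_1$ is attached a nilpotent orbit in $\fh_1^\vee$, which is principal only if $\tilde\sigma$ is a spin module. Let $\nu(\tilde\sigma)$ be half its neutral element. If $\tilde\sigma$ occurs in $Y\otimes\mathcal S$, then $|\nu_1|\leq|\nu(\tilde\sigma)|$. If equality holds, then $\tilde\sigma$ occurs in the Dirac cohomology of $Y$, and $\nu_1\in W_1\nu(\tilde\sigma)$.

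The spin modules occur in $V\otimes\mathcal S$ with total multiplicity $\dim\mathrm{Hom}_{W_1}(V,\bigwedge^\bullet V)=1$. So $Y\otimes\mathcal S$ contains some $\tilde\sigma$ whose orbit is not principal. That orbit lies in the closure of the subregular orbit. Hence $|\nu(\tilde\sigma)|\leq|\lambda_1|$, with equality only if the orbit is subregular. By (\ref{eq:norms}), equality holds throughout, and $\nu_1\in W_1\lambda_1$.
\end{proof}

\subsection{Global rigidity}

In this subsection roots, parabolic subgroups and principal series refer to $\bH$.

Suppose $\fh_1^\vee\neq0$, and let $\alpha_0$ be the simple root at the branch node of $\fh_1$. Then $\lambda$ takes the value $0$ on $\alpha_0^\vee$ and the value $1$ on every other simple coroot. For finite $v$, the representation $\pi_v^H(\lambda)$ is minimal on the first factor and trivial on the second (\cite{Sav}, \cite{GS}). Its set of exponents is
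\begin{equation}\label{eq:exponents}
\cE=\{s_{\alpha_k}\cdots s_{\alpha_1}(-\lambda)\},
\end{equation}
where $\alpha_0,\alpha_1,\dots,\alpha_k$ runs over the paths of length $k\geq0$ in the Dynkin diagram that start at the branch node and do not repeat a node (\emph{loc.\ cit.}).

One can also read (\ref{eq:exponents}) off from \cite{KL}. The Springer fiber is a tree of projective lines. Its fixed locus under $q_v^\lambda$ consists of the central line and one further point on each other line. Passing along a line of type $\alpha$ changes the exponent by $s_\alpha$.

For $k\geq1$, the exponent in (\ref{eq:exponents}) takes the following values on the simple coroots:
\begin{equation}\label{eq:values}
k\ \text{ at }\alpha_k,\qquad -(k+1)\ \text{ at the next node of that arm, if any},\qquad -1\ \text{ elsewhere}.
\end{equation}

\begin{proposition}\label{prop:rigid}
For any small endoscopic datum, let $\sigma$ be an irreducible subrepresentation of $L^2(\bH(F)\backslash\bH(\bA))$ with $\sigma_v\cong\pi^H_v(\lambda)$ for almost all $v$. Then $\sigma\cong\sigma_0$.
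\end{proposition}

\begin{proof}
We work with the space of automorphic forms in $\sigma$. If $\fh_1^\vee=0$, these forms are invariant under $\bH(F_v)$ for almost all $v$. The split group $\bH$ satisfies weak approximation, so they are constant.

Assume now that $\fh_1^\vee\neq0$. Fix a place $u$ of large residue characteristic with $\sigma_u\cong\pi^H_u(\lambda)$. For a simple root $\alpha$, let $\bP_\alpha=\bM_\alpha\mathbf N_\alpha$ be the corresponding standard parabolic subgroup of semisimple rank one. Let $i_\alpha:SL_2\to\bM_\alpha$ be the root homomorphism.

\smallskip
\emph{Step 1. The constant term of $\sigma$ along $\bB$ is nonzero.}
Since $\sigma_u$ is minimal, the forms in $\sigma$ are minimal in the sense of \cite{GGKPS}. By \cite[Theorem B]{GGKPS}, such a form is a sum of translates of its Whittaker coefficients, for characters supported on at most one simple root. So the constant term of $\sigma$ along some $\bP_\alpha$ is nonzero.

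Suppose the constant term along $\bB$ vanishes. Pulling back by $i_\alpha$, we obtain an irreducible cuspidal representation $\tau$ of $SL_2(\bA)$. For almost all $v$, $\tau_v$ is a spherical subquotient of a Jacquet module of $\pi_v^H(\lambda)$. So it is a subquotient of the principal series for $|\cdot|_v^{n_v}$, with $n_v$ an integer. It is unitary and, by strong approximation, nontrivial. Hence $n_v=0$.

Extend $\tau$ to a unitary cuspidal representation $\tilde\tau$ of $GL_2(\bA)$ (\cite{LL}). Up to finitely many Euler factors, the Rankin--Selberg L-function of $\tilde\tau\times\tilde\tau^\vee$ is then $\zeta_F^4$. But its pole at $1$ is simple. This is a contradiction.

\smallskip
\emph{Step 2. There is an embedding $\sigma\subset\bigotimes_vI_v(\mu)$ with $\mu\in\cE$.}
As a function on $\bT(F)\backslash\bT(\bA)$, the constant term along $\bB$ is a finite sum of characters times polynomials. Choose a character that occurs, and take the coefficient of a monomial of highest degree. This embeds $\sigma$ in the representation induced from a character $\omega$ of $\bT(F)\backslash\bT(\bA)$.

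For almost all $v$, the character $\omega_v$ occurs in the Jacquet module of $\pi_v^H(\lambda)$, so it is positive. Hence $\omega=|\cdot|^\mu$ for a single $\mu$, and $\mu\in\cE$. Let $\alpha_0,\dots,\alpha_k$ be the corresponding path. If $k=0$, then $\mu=-\lambda$, and Proposition \ref{prop:socle} finishes the proof. Assume $k\geq1$, and put $J=\{\alpha_0,\dots,\alpha_{k-1}\}$.

\smallskip
\emph{Step 3. For $\alpha\in J$, the functions in the image of $\sigma$ are left invariant under $i_\alpha(SL_2(\bA))$.}
By (\ref{eq:values}), $\langle\mu,\alpha^\vee\rangle=-1$. We claim that $s_\alpha\mu\notin\cE$. This element takes the value $1$ on $\alpha^\vee$. If it were in $\cE$, it would come from the path $\alpha_0,\alpha$, so $\alpha=\alpha_1$ and its value on $\alpha_0^\vee$ would be $-1$. But for $\alpha=\alpha_1\in J$ that value is $-2$. This proves the claim. All elements of $\cE$ have the same norm, so
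$$\cE\cap(\mu+\RR\alpha)=\{\mu\}.$$

For $\varphi\in\sigma$, decompose the constant term along $\bP_\alpha$ into generalized eigenfunctions for the connected center of $\bM_\alpha$. Let $\varphi'$ be the component corresponding to $|\cdot|^\mu$. The embedding of Step 2 factors through $\varphi\mapsto\varphi'$.

The restrictions of the $\varphi'$ to $\bM_\alpha(\bA)$ form a representation of $\bM_\alpha(F_u)$. After normalization, it is a quotient of a sum of copies of the Jacquet module of $\sigma_u$ along $\bP_\alpha$. Its exponents lie in $\cE\cap(\mu+\RR\alpha)$, so they all equal $\mu$. Therefore it has a finite filtration on whose quotients $SL_2(F_u)$ acts trivially. As $SL_2(F_u)$ is perfect, it acts trivially.

For $y\in\bM_\alpha(\bA)$, the function $x\mapsto\varphi'(i_\alpha(x)y)$ on $SL_2(\bA)$ is thus left $SL_2(F)$-invariant and right $SL_2(F_u)$-invariant. By strong approximation it is constant. Step 3 follows by the Iwasawa decomposition.

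\smallskip
\emph{Step 4. Conclusion.}
Let $\bM$ be the standard Levi subgroup with simple roots $\alpha_0,\dots,\alpha_k$. It has type $A_{n-1}$, where $n=k+2\geq3$. Let $v$ be any place. By Step 3 and induction in stages, $\sigma_v$ embeds in the representation induced from $D_v$, where $D_v\subset I_v^M(\mu)$ is the degenerate principal series defined by $J$.

We have $\langle\mu+\rho,\alpha_k^\vee\rangle=n-1$. So the pullback of $D_v$ to $SL_n(F_v)$ is the space of functions on $F_v^n\setminus\{0\}$ satisfying $f(tx)=|t|_v^{1-n}f(x)$. The degree $1-n$ lies strictly between $-n$ and $0$, so this representation is irreducible (\cite{Zel}, \cite{HL}). Hence $D_v=\pi_v^M(\mu)$.

By (\ref{eq:exponents}), $\mu$ is conjugate to $-\lambda$ under the Weyl group of $\bM$. Proposition \ref{prop:socle} for $\bM$ gives $D_v\subset I_v^M(-\lambda)$. Therefore $\sigma_v\subset I_v(-\lambda)$. Proposition \ref{prop:socle} for $\bH$ now gives $\sigma_v\cong\pi_v^H(-\lambda)$. Finally, $-\lambda\in W_H\lambda$.
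\end{proof}

\section{Automorphic Realizations}

We keep the notation of Section \ref{sec:small} until Section \ref{subsec:main}.

\subsection{Test functions}

The endoscopic data for $\bG$ are easy to describe. The Galois group acts trivially on $Z(\bG^\vee)$, so a locally trivial cocycle with values there is trivial. Also, centralizers of semisimple elements of $\bG^\vee$ are connected. Hence an endoscopic datum over $F$ is determined, up to equivalence, by the conjugacy class of its semisimple element modulo $Z(\bG^\vee)$.

\begin{proposition}\label{prop:test}
Let $v$ be a finite place. There are test functions $f_v$ on $\bG(F_v)$ and $\varphi_v$ on $\bH(F_v)$, supported on elliptic strongly $\bG$-regular elements, such that:
\begin{itemize}
\item[(i)] $\varphi_v$ is a transfer of $f_v$.
\item[(ii)] $f_v$ transfers to zero on every endoscopic datum for $\bG$ over $F$ which is not equivalent to $\bH$.
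\item[(iii)] $\varphi_v$ transfers to zero on every endoscopic datum for $\bH$ over $F$ other than $\bH$ itself.
\item[(iv)] $\tr\pi_v^H(\lambda)(\varphi_v)\neq0$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose an anisotropic maximal torus of $\bH$ over $F_v$. It transfers to a maximal torus $\bS$ of $\bG$ (\cite[Section 10]{Kot}). For $t\in\bS(F_v)$, write $t_H$ for the corresponding element of $\bH(F_v)$.

Apply Lemma \ref{lem:elliptic}(ii) to $\bH$ and a $\bG$-regular element of the Lie algebra of this torus. We find a nonempty compact open set $U\subset\bS(F_v)$ of strongly regular elements with two properties. First, no two elements of $U$ are stably conjugate. Second, the sum of the character of $\pi_v^H(\lambda)$ over the stable class of $t_H$ is a nonzero constant for $t\in U$.

The conjugacy classes in the stable class of $t\in U$ are indexed by the finite abelian group $\ker\big(H^1(F_v,\bS)\to H^1(F_v,\bG)\big)$. Let $r$ be its order. Since $\bS$ is anisotropic, its character group is
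$$\mathfrak K=(\bS^\vee)^{\mathrm{Gal}(\bar F_v/F_v)}/Z(\bG^\vee).$$
Suppose $(\bH',s')$ is an endoscopic datum and $\gamma\in\bH'(F_v)$ matches $t$. The matching identifies $\bS^\vee$ with a maximal torus of $\bH'^\vee$, and $s'$ gives an element $\kappa(s',\gamma)\in\mathfrak K$. As $t'$ runs over the stable class of $t$, the transfer factor $\Delta_{\bH'}(\gamma,t')$ is a nonzero multiple of the character $\kappa(s',\gamma)$.

Choose $f_v$, supported on the stable classes that meet $U$, with
$$O_{t'}(f_v)=\Delta_\bH(t_H,t')^{-1}\qquad\text{for $t'$ stably conjugate to }t\in U.$$
This is possible because conjugation is a submersion on the strongly regular set. By orthogonality of characters, the transfer of $f_v$ to $\bH'$ vanishes at $\gamma$ unless $\gamma$ matches some $t\in U$ and $\kappa(s',\gamma)=\kappa(s,t_H)$. In that case $s'$ is conjugate to an element of $sZ(\bG^\vee)$. This proves (ii).

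Suppose now that $(\bH',s')=(\bH,s)$ and $\kappa(s,\gamma)=\kappa(s,t_H)$. The two identifications of $\bS^\vee$ with $\bT^\vee$ differ by some $w\in W$ with $w(s)\in sZ(\bG^\vee)$. By Lemma \ref{lem:data}(i), $w(s)=s$. So $w\in W_H$, and $\gamma$ is stably conjugate to $t_H$. Thus a transfer of $f_v$ to $\bH$ must have stable orbital integral $r$ at $t_H$ for $t\in U$, and $0$ on all other stable classes.

Let $r_H$ be the number of conjugacy classes in the stable class of $t_H$. Choose $\varphi_v$, supported on the stable classes of the $t_H$ with $t\in U$, whose orbital integral is $r/r_H$ on every conjugacy class in them. Then (i) holds. The Weyl integration formula and the choice of $U$ give (iv).

Finally, a proper endoscopic datum for $\bH$ has a semisimple element which is not central in $\bH^\vee$. It therefore defines a nontrivial character on the classes in any elliptic stable class that it matches. The orbital integrals of $\varphi_v$ are constant on stable classes, so (iii) holds.
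\end{proof}

\subsection{Comparison of trace formulas}

\begin{theorem}\label{thm:transfer}
Let $\pi$ be a member of the packet $\Pi_\psi$ for $G=\bG(F_\infty)$, and suppose that $\tr\tau_\psi(\pi)(s)\neq0$. Then $\pi$ is the archimedean component of an irreducible subrepresentation of $L^2(\bG(F)\backslash\bG(\bA))$ whose Satake parameter at almost every $v$ is $q_v^\lambda$.
\end{theorem}

\begin{proof}
Choose a finite set $\Sigma$ of at least two finite places. Take it large enough that, at finite places outside $\Sigma$, the group $\bG$ is split and spherical functions transfer by the Satake isomorphism. Let $f_\Sigma$ and $\varphi_\Sigma$ be the products over $v\in\Sigma$ of the functions of Proposition \ref{prop:test}.

Let $f_\infty$ be any test function on $G$, with transfer $\varphi_\infty$. Let $h$ be any element of the spherical Hecke algebra of $\bG$ away from $\Sigma\cup\{\infty\}$, and let $h^H$ be its image in that of $\bH$. Put
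$$f=f_\infty\otimes f_\Sigma\otimes h,\qquad\varphi=\varphi_\infty\otimes\varphi_\Sigma\otimes h^H.$$

By Theorem \ref{thm:stab} and Proposition \ref{prop:test}(i) and (ii), $T^\bG(f)$ is a nonzero multiple of $ST^\bH(\varphi)$. By Theorem \ref{thm:stab} for $\bH$ and Proposition \ref{prop:test}(iii), so is $T^\bH(\varphi)$. The two sums $ST^\bH(\varphi)$ agree, because $\varphi_\Sigma$ is supported on strongly $\bG$-regular elements. Theorem \ref{thm:simple} now gives
\begin{equation}\label{eq:compare}
\sum_{\pi'}a^\bG(\pi')\tr\pi'(f)=c\sum_\sigma a^\bH(\sigma)\tr\sigma(\varphi),
\end{equation}
with a constant $c\neq0$ independent of $f_\infty$ and $h$.

Fix $f_\infty$ and vary $h$. Each side of (\ref{eq:compare}) is the integral of the Satake transform of $h$ against a finite atomic measure on $\prod_v\bT^\vee/W$. All the representations involved are unitary. So both measures are supported on a compact set of families $(c_v)$ in which $\bar c_v$ is conjugate to $c_v^{-1}$. On this set the Satake transforms form an algebra which separates points and is closed under complex conjugation. By the Stone--Weierstrass theorem, the measures coincide.

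Hence (\ref{eq:compare}) remains true if we keep only the representations whose Satake parameter at every finite $v\notin\Sigma$ is $W$-conjugate to $q_v^\lambda$. We do so, and take $h=1$.

Let $\sigma$ be a remaining term on the right. By Proposition \ref{prop:satake}, $\sigma_v\cong\pi_v^H(\lambda)$ for all finite $v\notin\Sigma$. By Lemma \ref{lem:elliptic}(i), $a^\bH(\sigma)$ is its multiplicity in the discrete spectrum. By Proposition \ref{prop:rigid}, this is zero unless $\sigma\cong\sigma_0$. By Theorem \ref{thm:spherical}, $a^\bH(\sigma_0)>0$. In view of Proposition \ref{prop:test}(iv), the right side is a nonzero multiple of $\tr\pi^H_\infty(\lambda)(\varphi_\infty)$. By Lemma \ref{lem:packetH} and Theorem \ref{thm:ABV}(iii), this is a nonzero multiple of $\tr\eta_\psi^G(s)(f_\infty)$.

On the left, Lemma \ref{lem:elliptic}(i) shows in the same way that $a^\bG(\pi')$ is the multiplicity of $\pi'$ in the discrete spectrum. For an irreducible unitary representation $\varpi$ of $G$, put
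$$b(\varpi)=\sum_{\pi'_\infty\cong\varpi}a^\bG(\pi')\tr\pi'_\Sigma(f_\Sigma),$$
the sum being over the remaining terms. We have shown that
\begin{equation}\label{eq:final}
\sum_\varpi b(\varpi)\tr\varpi(f_\infty)=c'\tr\eta^G_\psi(s)(f_\infty)
\end{equation}
for all $f_\infty$, with a constant $c'\neq0$.

Let $z$ be an element of the center of the enveloping algebra which acts by zero on the members of $\Pi_\psi$. Replacing $f_\infty$ by $zf_\infty$ kills the right side of (\ref{eq:final}). Linear independence of characters holds for absolutely convergent sums of unitary characters (\cite[Lemma 6.1]{LL}). So $b(\varpi)=0$ unless $z$ acts by zero on $\varpi$.

Thus only the finitely many representations with the infinitesimal character of $\Pi_\psi$ appear in (\ref{eq:final}). We may now compare coefficients. By (\ref{eq:eta}), $\pi$ is unitary and $b(\pi)\neq0$.
\end{proof}

\begin{corollary}\label{cor:primetop}
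If $\pi\in\Pi_\psi$ and $p\nmid m_\psi(\pi)$, then $\pi$ is discretely automorphic.
\end{corollary}

\begin{proof}
The number $\tr\tau_\psi(\pi)(s)$ is a sum of $m_\psi(\pi)$ roots of unity of $p$-power order. It is congruent to $m_\psi(\pi)$ modulo the prime above $p$, so it is nonzero. Theorem \ref{thm:transfer} embeds $\pi$ in $L^2(\bG(F)\backslash\bG(\bA)/K_f)$ for some compact open subgroup $K_f$. This space is a finite sum of spaces $L^2(\Gamma\backslash G)$ with $\Gamma$ a congruence subgroup.
\end{proof}

\subsection{Main results}\label{subsec:main}

Theorem \ref{thm:real} is the case $F=\QQ$ of Corollary \ref{cor:primetop}. From now on $F$ is imaginary quadratic, and $\bG$ is split and simply connected.

\begin{proof}[Proof of Theorem \ref{thm:complex}\textup{(i)}]
We may assume that $\bG$ is simple. Let $\pi$ be special unipotent, attached to a distinguished orbit $\cO^\vee$. It factors through the adjoint group.

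Suppose $\bG\to\bG'$ is a central isogeny and $\Gamma'\subset\bG'(F)$ is a congruence subgroup. Its preimage $\Gamma\subset\bG(F)$ is a congruence subgroup, and $L^2(\Gamma'\backslash G')\subset L^2(\Gamma\backslash G)$. So it suffices to treat one such $\bG'$, chosen at our convenience.

\smallskip
\emph{Case 1: $A(\cO^\vee)=1$.} Then $\pi=\pi_\infty(\lambda)$, and Theorem \ref{thm:spherical} applies.

\smallskip
\emph{Case 2: $\cO^\vee$ is in Table \ref{table}.} Take $\bG'$ adjoint. By Proposition \ref{prop:bound}, $m_\psi(\pi)$ is positive and at most $1$, $2$, $3$ or $6$, according as $A(\cO^\vee)$ is $S_2$, $S_3$, $S_4$ or $S_5$. The sets of primes listed in these four cases are
$$\{2\},\qquad\{3\},\qquad\{2,3\},\qquad\{2,5\}.$$
In each case one of them does not divide $m_\psi(\pi)$. Corollary \ref{cor:primetop} applies.

\smallskip
\emph{Case 3: the remaining orbits.} These are in types $B$, $C$ and $D$, and we deduce the result from Arthur's work. Take $\bG'$ to be a split symplectic or special orthogonal group. The orbit $\cO^\vee$ has a partition with distinct parts $a_i$. It defines a discrete global parameter $\boxplus_i(1\boxtimes[a_i])$. Its component group $\mathcal A$ is an elementary abelian $2$-group, equal to the local component group at every place. Its sign character is trivial.

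By \cite[Th\'eor\`eme 10.1]{MR}, $\pi$ belongs to Arthur's packet at $\infty$. Let $\epsilon$ be its character of $\mathcal A$. At a finite place $v$, Arthur's packet consists of the Aubert duals of a discrete series L-packet, and every character of $\mathcal A$ is attained on it (\cite[Section 7.1]{Art13}, \cite{AGIKMS}). Choose a member with character $\epsilon$ at one finite place, and the spherical member at all others.

The product of the local characters is trivial. By the multiplicity formula \cite[Theorem 1.5.2]{Art13}, the tensor product occurs in the discrete spectrum. For even orthogonal groups the formula gives $\pi$ only up to the outer automorphism. That automorphism is defined over $F$, so it preserves discrete automorphy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}\textup{(ii)}]
Let $\psi:\CC^\times\times SL_2(\CC)\to\bG^\vee$ be an Arthur parameter. Choose a maximal torus in its centralizer, and let $\bL^\vee$ be the centralizer of that torus. Then $\psi(\CC^\times)$ lies in the connected center of $\bL^\vee$, and $\psi|_{SL_2(\CC)}$ corresponds to a distinguished orbit for $\bL^\vee$.

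Let $\bP=\bL\bU$ be a corresponding parabolic subgroup of $\bG$. Let $\bL'$ be the derived group of $\bL$; it is simply connected. The members of the packet for $L=\bL(\CC)$ have the form $\chi\otimes\pi_L$. Here $\chi$ is a unitary character of $L/L'$, and $\pi_L$ is a special unipotent representation of the adjoint group of $L$ attached to that orbit. By Theorem \ref{thm:ABV}(iii), each $\pi\in\Pi_\psi$ is a constituent of some $\Ind_P^G(\chi\otimes\pi_L)$.

By part (i), $\pi_L$ is unitary and embeds in $L^2(\Gamma'\backslash L')$ for a congruence subgroup $\Gamma'$. We finish with the argument of Burger, Li and Sarnak (\cite{BLS}, \cite{BS}).

Put $\bR=\bL'\bU$. Choose a principal congruence subgroup $\Gamma\subset\bG(F)$ so small that $\Lambda=\Gamma\cap\bR(F)$ projects into $\Gamma'$. The image has finite index, and $\Lambda\cap U$ is cocompact in $U$. So $\pi_L$, extended trivially on $U$, embeds in $L^2(\Lambda\backslash R)$. Hence
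$$L^2(\Lambda\backslash G)\ \supset\ \Ind_R^G\pi_L\ \cong\ \int^\oplus\Ind_P^G(\chi'\otimes\pi_L)\,d\chi',$$
where $\chi'$ runs over the unitary characters of $L/L'$. By continuity of induction, $\pi$ is weakly contained in $L^2(\Lambda\backslash G)$.

Let $\Gamma(n)\subset\Gamma$ be the kernel of reduction modulo $n$, and put $\Gamma_n=\Lambda\,\Gamma(n!)$. These groups decrease. Their intersection is $\Lambda$, since an element of all of them satisfies the equations of $\bR$ modulo every integer.

Any compact subset of $\Lambda\backslash G$ therefore injects into $\Gamma_n\backslash G$ for large $n$. So on a given compact subset of $G$, the matrix coefficient of a compactly supported function on $\Lambda\backslash G$ agrees with a matrix coefficient of $L^2(\Gamma_n\backslash G)\subset L^2(\Gamma(n!)\backslash G)$. The support of $L^2(\Lambda\backslash G)$ is thus contained in the automorphic dual.
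\end{proof}

\begin{remark}
Case 3 uses Arthur's classification, whose proof has been completed in \cite{AGIKMS} and \cite{HD}. It is not needed when $\bG$ is exceptional. Indeed, the classical factors of Levi subalgebras of $\fg^\vee$ then have type $A$, $B_2$, $B_3$, $C_3$, or $D_n$ with $n\leq7$. The only distinguished orbit in these types with $A(\cO^\vee)\neq1$ is $C_3(a_1)$, which is in Table \ref{table}. So for exceptional groups, Theorems \ref{thm:complex} and \ref{thm:real} do not depend on the weighted fundamental lemma.
\end{remark}

\end{document}
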